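\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\KGL}{\mathrm{KGL}}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Simp}{Simp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
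\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{example}[thm]{Example}

\title{Homotopy types and motives of fine compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two fine compactified Jacobians of a reduced complex curve with planar singularities are simple homotopy equivalent, although they need not be homeomorphic. Over an algebraically closed field $k$ of any characteristic, their cohomological motives are equivalent as commutative algebras in $\SH(k)$. In particular, the integral cohomology ring and the homotopy K-theory ring do not depend on the stability condition. The statement for rational cohomology rings was conjectured by Bae, Maulik, Shen and Yin, and was recently proved by other means.
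\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection*{Main result}
The Jacobian of a reducible curve has many fine compactifications, one for each general stability condition. When the curve has planar singularities, these are birational singular Calabi--Yau varieties, and the number of homeomorphism types among them can be arbitrarily large \cite[Theorems~A and~B]{MRV17}. We show that they have only one homotopy type and only one motive.

By a fine compactified Jacobian we mean the one attached to a general V-stability condition in the sense of \cite{FPV25}. This includes those attached to general polarizations in \cite{Est01,MRV17}; see Section~\ref{sec:preliminaries}.

\begin{alphthm}\label{thm:main}
Let $C$ be a connected reduced projective curve with planar singularities over an algebraically closed field $k$. Let $J$ and $J'$ be fine compactified Jacobians of $C$, of any degrees, with structure maps $p$ and $p'$.
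\begin{enumerate}
\item There is an equivalence
\[
p_*\one_J\simeq p'_*\one_{J'}
\]
in $\CAlg(\SH(k))$. The homotopy K-theory spectra $\KH(J)$ and $\KH(J')$ are equivalent as $E_\infty$-rings. For $n$ invertible in $k$, the \'etale cohomology rings of $J$ and $J'$ with coefficients in $\Z/n$ are isomorphic.
\item If $k=\C$, then $J(\C)$ and $J'(\C)$ are simple homotopy equivalent. In particular, they have isomorphic homotopy groups and isomorphic integral cohomology rings.
\end{enumerate}
\end{alphthm}

The closest earlier results concern polarizations and rational cohomology over $\C$. Migliorini, Shende and Viviani proved that $J$ and $J'$ have the same Betti numbers \cite{MSV21}. Bae, Maulik, Shen and Yin proved that the rings $H^*(J,\Q)$ and $H^*(J',\Q)$ have isomorphic associated graded rings for the perverse filtration, and conjectured that the rings themselves are isomorphic \cite[Theorem~0.8 and Conjecture~0.9]{BMSY25}. That conjecture was proved in \cite[Theorem~0.9]{MDT26}, where deformation quantization is used to identify each ring with its associated graded ring. These arguments rest on the decomposition theorem, which requires coefficients of characteristic zero. Theorem~\ref{thm:main} gives the integral, homotopical and motivic forms of the conjecture, and its proof is independent of those results.

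The varieties attached to two polarizations are also derived equivalent in characteristic zero \cite{MRV19}. This compares their K-groups, but not the products on them. Two limits to Theorem~\ref{thm:main} should be noted. For universal compactified Jacobians over $\overline{\mathcal M}_{g,1}$ with $g\geq4$, the cohomology does depend on the stability condition as an algebra over the cohomology of the base \cite[Theorem~0.5]{BMSY25}. For a single curve with a nonplanar singularity, even the Betti numbers can depend on it (Example~\ref{ex:nonplanar}).

\subsection*{The geometric input}

We realize $J$ and $J'$ as the fibers over one point of two proper morphisms $Z\to B$ and $Z'\to B$. The base carries a function $t$ vanishing at that point. Both total spaces are smooth over the $t$-line, and they are isomorphic where $t\neq0$. We call these data a \emph{twin degeneration}; see Definition~\ref{defn:twin}.

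\begin{alphthm}[Specialization]\label{thm:specialization}
Let $J$ and $J'$ be proper $k$-schemes that admit a twin degeneration. Then $p_*\one_J\simeq p'_*\one_{J'}$ in $\CAlg(\SH(k))$. If $k=\C$, then $J(\C)$ and $J'(\C)$ are simple homotopy equivalent.
\end{alphthm}

Such pairs of families, with $B$ a curve and smooth fibers, were constructed by Huybrechts for birational hyper-K\"ahler manifolds \cite{Huy99} and applied to Chow rings by Rie{\ss} \cite{Rie14}. In that case the motivic assertion is due to Wu \cite[Propositions~4.1 and~4.2]{Wu26}, who applies Ayoub's nearby cycles \cite{Ayo07} to commutative algebras. We use the same method over a base of any dimension, which allows singular fibers. The main new step is the construction of the families.

\begin{alphthm}\label{thm:twin}
Any two fine compactified Jacobians of a connected reduced projective curve with planar singularities over an algebraically closed field admit a twin degeneration.
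\end{alphthm}

\subsection*{Summary of the proof}

Let $C_1,\dots,C_r$ be the components of $C$, and let $S$ be the base of a versal deformation. Choose plane coordinates $x,y$ at each singular point. On a deformation of $C$, the form $y\,dx$ has a residue around each branch. Adding these residues over the branches of $C_i$ gives a formal function $\lambda_i$ on $S$, and $\sum_i\lambda_i=0$.

These functions have two properties. If a subcurve $\bigcup_{i\in I}C_i$ persists in a deformation, then $\sum_{i\in I}\lambda_i$ vanishes along it. Moreover, the map $\lambda$ to the hyperplane $\{\sum_ia_i=0\}\subset\A^r$ is a submersion on the deformation space of $(C,F)$ whenever $F$ is a simple torsion-free sheaf of rank one. After approximating $\lambda$ by an algebraic map, we take $B$ to be the preimage of a general line through the origin. Away from the origin of the line all the curves are integral, so the stability condition plays no role there.

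The map $\lambda$ acts as the parameter of a complex moment map. Moving that parameter off all walls is a standard device for quiver varieties \cite{CBVdB04} and toric hyper-K\"ahler varieties \cite{HS02}. For the relation between the latter and Jacobians of nodal curves, see \cite{DMS24}.

Section~\ref{sec:specialization} proves Theorem~\ref{thm:specialization}, and Section~\ref{sec:residues} establishes the two properties of $\lambda$. Theorems~\ref{thm:twin} and~\ref{thm:main} are deduced in Section~\ref{sec:jacobians}.

\section{Preliminaries}\label{sec:preliminaries}

The field $k$ is algebraically closed, of arbitrary characteristic. We write $\SH(T)$ for the stable motivic homotopy $\infty$-category of a scheme $T$, and $\one_T$ for its unit. From the six-functor formalism we need homotopy invariance, localization, smooth and proper base change, and the projection formula for proper morphisms \cite{Ayo07,Hoy17}. Pullbacks are symmetric monoidal and pushforwards are lax symmetric monoidal, so both act on commutative algebras.

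If $T$ carries a function $t$, we write $i\colon T_0\to T$ for its zero scheme and $j\colon T_\eta\to T$ for the open complement.

\begin{defn}\label{defn:twin}
A \emph{twin degeneration} for two proper $k$-schemes $J$ and $J'$ consists of:
\begin{enumerate}
\item an affine $k$-scheme $B$ of finite type, a function $t\colon B\to\A^1$, and a point $0\in B_0(k)$;
\item proper morphisms of schemes $q\colon Z\to B$ and $q'\colon Z'\to B$ such that $tq$ and $tq'$ are smooth;
\item isomorphisms $q^{-1}(0)\simeq J$ and $q'^{-1}(0)\simeq J'$;
\item an isomorphism $Z_\eta\simeq Z'_\eta$ over $B_\eta$.
\end{enumerate}
\end{defn}

We recall the definitions of \cite{FPV25}. A subcurve of a connected reduced projective curve $C$ is a union of irreducible components. A subcurve $Y$ is \emph{biconnected} if $Y$ and its complementary subcurve $Y^c$ are nonempty and connected. A \emph{general V-stability condition} of characteristic $\chi$ assigns an integer $\fs_Y$ to each biconnected $Y$, in such a way that
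\[
\fs_Y+\fs_{Y^c}=\chi+1,
\qquad
\fs_{Y_1}+\fs_{Y_2}+\fs_{Y_3}-\chi\in\{1,2\}.
\]
The second condition is imposed whenever $C$ is the union of three biconnected subcurves, no two of which share a component. The \emph{fine compactified Jacobian} $J(\fs)$ parametrizes the torsion-free sheaves $F$ of rank one with $\chi(F)=\chi$ and
\begin{equation}\label{eq:stability}
\chi(F_Y)\geq\fs_Y\qquad\text{for all biconnected }Y.
\end{equation}
Here $F_Y$ is $F|_Y$ modulo torsion. A polarization assigns rational weights $\phi_i$ with sum $\chi$ to the components. It is general if the total weight $\phi_Y$ of each biconnected subcurve is not an integer, and it then defines the condition $\fs_Y=\lceil\phi_Y\rceil$.

For a flat projective family $\cC\to T$ of connected reduced curves, let $\Simp^\chi(\cC/T)$ be the moduli space of simple torsion-free sheaves of rank one and Euler characteristic $\chi$. It is an algebraic space locally of finite type over $T$, and it is proper over the open set where the fibers are geometrically integral \cite{AK80}. We use the following result.

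\begin{thm}[{\cite[Theorems~A--C]{FPV25}}]\label{thm:FPV}
Let $\cC\to T$ be a flat projective family of connected reduced curves with planar singularities over a noetherian scheme. Suppose that there are sections through the smooth locus which together meet every component of every geometric fiber. Let general V-stability conditions of characteristic $\chi$ be given on the geometric fibers, compatibly with specialization. Then \eqref{eq:stability} defines an open subspace of $\Simp^\chi(\cC/T)$. This subspace is a scheme, proper and flat over $T$ with nonempty fibers. It is regular along the fiber over any point at which $\cC\to T$ is versal.
\end{thm}

For polarizations, see \cite{Est01} and \cite[Theorem~C]{MRV17}. The regularity goes back to \cite{FGvS99}.

From now on, $C$, $J$ and $J'$ are as in Theorem~\ref{thm:main}, except in Section~\ref{sec:specialization}. The components of $C$ are $C_1,\dots,C_r$. For $I\subset\{1,\dots,r\}$, put $C_I=\bigcup_{i\in I}C_i$. For a vector $a=(a_i)$, put $a_I=\sum_{i\in I}a_i$.

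\begin{lem}[Limits of subcurves]\label{lem:limits}
Let $\mathcal X$ be a flat projective family of geometrically reduced curves over a discrete valuation ring. Let $Y$ and $Y^c$ be nonempty complementary subcurves of the generic fiber. Their closures meet the special fiber, as sets, in nonempty complementary subcurves. A section through the smooth locus meets $Y$ if and only if it meets the limit of $Y$. If $Y$ is geometrically connected, so is its limit.
\end{lem}

\begin{proof}
The two closures are proper and flat of relative dimension one, and they cover $\mathcal X$. The smooth locus of the family is regular, so none of its points lies on both closures. It is also dense in the special fiber. This gives the first two assertions. The last one is Zariski's connectedness theorem.
\end{proof}

\begin{lem}[Families over a versal base]\label{lem:families}
There are a smooth affine $k$-scheme $S$, a point $0\in S(k)$, a flat projective family $\cC\to S$ of connected reduced curves with $\cC_0=C$ which is versal at $0$, an integer $\chi$, and open subspaces
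\[
\cJ,\ \cJ'\subset\Simp^\chi(\cC/S)
\]
with the following properties.
\begin{enumerate}
\item Both are schemes, smooth over $k$ and proper over $S$. Their fibers over $0$ are isomorphic to $J$ and $J'$.
\item They coincide over the open subset of $S$ where the curves are geometrically integral.
\end{enumerate}
\end{lem}

\begin{proof}
The curve $C$ is a reduced local complete intersection. The Hilbert scheme of a sufficiently positive embedding is therefore smooth at $[C]$, and its universal family is versal there. On an affine \'etale neighborhood $S$ of this point, all geometric fibers are connected and reduced with planar singularities, and there are sections $\sigma_i$ through the smooth locus with $\sigma_i(0)\in C_i$.

Let $T$ be the henselization of $S$ at $0$. For a subcurve $Y$ of a geometric fiber over $T$, let $I(Y)$ be the set of indices $i$ such that $\sigma_i$ meets $Y$. By Lemma~\ref{lem:limits}, this set is unchanged under specialization and is nonempty if $Y$ is nonempty. Moreover, $C_{I(Y)}$ is biconnected if $Y$ is. If $J=J(\fs)$, the integers $\fs_{C_{I(Y)}}$ thus define compatible general V-stability conditions on the fibers. Theorem~\ref{thm:FPV} extends $J$ over $T$, and likewise $J'$. Tensoring the sheaves of the second family by a power of $\cO(\sigma_1)$ makes the two Euler characteristics equal.

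Both open subspaces are of finite presentation over $T$. They descend to open subspaces that are proper schemes over an \'etale neighborhood of $0$, which we again call $S$. They are smooth over $k$ along their central fibers, and by properness they are smooth everywhere once $S$ is shrunk.

On an integral curve the condition \eqref{eq:stability} is empty. Consider the points of $S$ with geometrically integral fiber over which $\cJ$ and $\cJ'$ differ. They form a constructible set that contains no generization of $0$. Removing its closure gives (2).
\end{proof}

\section{Specialization}\label{sec:specialization}

Let $\Lambda\in\CAlg(\SH(k))$ be the pushforward of $\one_{\Gm}$. Restriction to $1\in\Gm$ gives an augmentation $\Lambda\to\one$. We also write $\Lambda$ for its pullback to any $k$-scheme.

Let $T$ be a $k$-scheme of finite type with a function $t$. Pulling back the counit along $t\colon T_\eta\to\Gm$ gives an algebra map $\Lambda\to\one_{T_\eta}$, and by adjunction a map $\Lambda\to j_*\one_{T_\eta}$. Hence $i^*j_*E$ is a commutative $\Lambda$-algebra, functorially in $E\in\CAlg(\SH(T_\eta))$. Put
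\[
\Upsilon(E)=(i^*j_*E)\otimes_\Lambda\one\in\CAlg(\SH(T_0)).
\]
This is a form of the unipotent nearby cycle functor of \cite[Chapter~3]{Ayo07}. We prove the one property that we need.

\begin{prop}[Recovering the special fiber]\label{prop:motivic}
Let $B$ be a $k$-scheme of finite type with a function $t$. Let $q\colon Z\to B$ be proper, with $tq$ smooth. Then
\[
(q_0)_*\one_{Z_0}\simeq\Upsilon\bigl((q_\eta)_*\one_{Z_\eta}\bigr)
\]
in $\CAlg(\SH(B_0))$.
\end{prop}

\begin{proof}
For $A\in\CAlg(\SH(T))$, the unit $A\to j_*j^*A$ induces a map of commutative $\Lambda$-algebras
\[
\theta_A\colon i^*A\otimes\Lambda\longrightarrow i^*j_*j^*A.
\]
We show that it is an equivalence for $T=B$ and $A=q_*\one_Z$.

First take $T=\A^1$, with structure map $u$, and $A=\one$. Then $\theta_A$ is the value on $j_*\one$ of the transformation
\[
u_*\simeq i^*u^*u_*\longrightarrow i^*.
\]
This transformation is invertible on objects $u^*M$ by homotopy invariance. It is invertible on objects $i_*M$ because $ui=\mathrm{id}$ and $i^*i_*\simeq\mathrm{id}$. The localization sequence $i_*i^!\one\to\one\to j_*\one$ shows that it is invertible on $j_*\one$.

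Next take $T=Z$ and $A=\one_Z$. Smooth base change along $tq$ identifies $\theta_A$ with the pullback of the preceding equivalence. Finally, proper base change and the projection formula identify $\theta_{q_*\one_Z}$ with $(q_0)_*\theta_{\one_Z}$, so it too is an equivalence.

Apply $-\otimes_\Lambda\one$ to $\theta_{q_*\one_Z}$. The result is an equivalence of commutative algebras $i^*q_*\one_Z\simeq\Upsilon(j^*q_*\one_Z)$, and base change gives the statement.
\end{proof}

The proof uses only the formal properties listed in Section~\ref{sec:preliminaries}. It therefore applies unchanged to \'etale sheaves of $\Z/n$-modules with $n$ invertible in $k$, and to sheaves of abelian groups in the complex topology when $k=\C$.

\begin{prop}[Regular neighborhoods]\label{prop:topological}
For a twin degeneration over $\C$, the fibers $J(\C)\subset Z_0(\C)$ and $J'(\C)\subset Z'_0(\C)$ have compact neighborhoods $N$ and $N'$ that are diffeomorphic manifolds with boundary. For suitable triangulations, $N$ collapses onto $J(\C)$ and $N'$ collapses onto $J'(\C)$.
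\end{prop}

\begin{proof}
We identify schemes with their spaces of complex points. Embed $B$ as a closed subset of an affine space, with $0$ at the origin, and put $\rho(z)=\|q(z)\|^2$. This is a proper real analytic function on the manifold $Z$. Its restriction to the manifold $Z_0$ has zero set $J$ and a discrete set of critical values. For small $b>0$, the set
\[
N=\{z\in Z_0:\rho(z)\leq b\}
\]
is thus a compact manifold with boundary.

By the triangulation theorem for subanalytic functions \cite[Section~II.3]{Shi97}, the compact set $Z_0\cap\{\rho\leq1\}$ has a triangulation in which $\rho$ is affine on each simplex. Then $J$ is a full subcomplex. If $b$ is smaller than all positive values of $\rho$ at vertices, then $N$ is a derived neighborhood of $J$, and it collapses onto $J$ \cite[Chapter~3]{RS72}. Define $\rho'$ and $N'$ in the same way, with the same small $b$.

The function $t$ is a submersion on $Z$. The map $(\rho,t)$ is a submersion where $\rho=b$ and $t=0$, and by compactness also where $\rho=b$ and $|t|$ is small. Ehresmann's theorem for manifolds with boundary gives, for small $\delta\neq0$, diffeomorphisms
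\[
N\simeq\{\rho\leq b,\ t=\delta\},
\qquad
N'\simeq\{\rho'\leq b,\ t=\delta\}.
\]
The sets on the right are the preimages in $Z$ and $Z'$ of one subset of $B_\eta$. The isomorphism $Z_\eta\simeq Z'_\eta$ identifies them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:specialization}]
The isomorphism $Z_\eta\simeq Z'_\eta$ and Proposition~\ref{prop:motivic} give an equivalence
\begin{equation}\label{eq:relative}
(q_0)_*\one_{Z_0}\simeq(q'_0)_*\one_{Z'_0}
\end{equation}
in $\CAlg(\SH(B_0))$. Pulling back to $0$ and using proper base change proves the first assertion.

For the second, consider the maps $J\hookrightarrow N\simeq N'\hookleftarrow J'$ of Proposition~\ref{prop:topological}. The two inclusions are simple homotopy equivalences. So is the middle map, since it is a homeomorphism of compact polyhedra \cite{Cha74}.
\end{proof}

\section{Residues}\label{sec:residues}

We keep the families of Lemma~\ref{lem:families}. Put $R=\widehat\cO_{S,0}$, with maximal ideal $\fm$.

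\begin{setup}\label{setup:residues}
Let $P$ be a singular point of $C$. Write $A=\widehat\cO_{C,P}=k[[x,y]]/(f)$. Its total ring of fractions is $K=\prod_\gamma K_\gamma$, with one Laurent series field for each branch $\gamma$ at $P$. On each branch at least one of $dx$ and $dy$ is nonzero. After a general linear change of coordinates, $dx$ is nonzero on every branch. By Weierstrass preparation we may take $f\in k[[x]][y]$ to be a Weierstrass polynomial, of degree $d$. Then
\[
K=A[1/x]=k((x))[y]/(f)
\]
is \'etale over $k((x))$, and $f_y$ is invertible in $K$.

Let $R'$ be a local Artin $k$-algebra with residue field $k$, and let $h\in R'[[x]][y]$ be a monic lift of $f$. The algebra $R'((x))[y]/(h)$ is finite free over $R'((x))$ and is a nilpotent thickening of $K$. The idempotent of the factor $K_\gamma$ has a unique idempotent lift $e_\gamma$ to it. Define
\[
r_\gamma(h)=\Res_{x=0}\Tr(e_\gamma y)\,dx\in R',
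\]
where the trace is taken over $R'((x))$. This definition commutes with change of $R'$. We have $\sum_\gamma r_\gamma(h)=0$, because $\Tr(y)\in R'[[x]]$. Also $r_\gamma(f)=0$, because $y$ is integral over $k[[x]]$ in each $K_\gamma$.

By flatness and Weierstrass preparation, we can fix a presentation
\[
\widehat\cO_{\cC,P}=R[[x]][y]/(\tilde f)
\]
in which $\tilde f$ is a Weierstrass polynomial lifting $f$. The elements $r_\gamma(\tilde f\bmod\fm^n)$ define an element $r_\gamma\in\fm$. Make these choices at every singular point of $C$, and put
\[
\lambda_i=\sum_{\gamma\subset C_i}r_\gamma\in\fm.
\]
The sum runs over all branches, at all singular points, that lie on $C_i$. We have $\lambda_1+\dots+\lambda_r=0$.
\end{setup}

For a node with deformation $uv=s$, take $x=u+v$ and $y=v$. The two residues are then $s$ and $-s$. For a nodal curve with such coordinates, $\lambda$ is the boundary map of the dual graph applied to the smoothing parameters.

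\begin{prop}[Reducible deformations]\label{prop:reducible}
Let $\alpha\colon R\to V=k[[u]]$ be a local $k$-algebra map such that the generic fiber of $\cC_V$ is geometrically reducible. Then $\alpha(\lambda_I)=0$ for some nonempty proper subset $I\subset\{1,\dots,r\}$.
\end{prop}

\begin{proof}
After a finite extension of $V$, which is again a power series ring over $k$, the generic fiber is a union $Y\cup Y^c$ of nonempty complementary subcurves. By Lemma~\ref{lem:limits}, their limits are $C_I$ and $C_{I^c}$ for a nonempty proper subset $I$.

Fix a singular point $P$, and let $h=\alpha(\tilde f)$, so that $\widehat\cO_{\cC_V,P}=V[[x,y]]/(h)$. In the factorial ring $V[[x,y]]$, the polynomial $h$ is a product of irreducible Weierstrass polynomials. Each factor defines a minimal prime of $\widehat\cO_{\cC_V,P}$. Since completion is flat, this prime lies over a generic point of $Y$ or of $Y^c$. Grouping the factors accordingly gives
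\[
h=h_1h_2,\qquad h_1,h_2\in V[[x]][y]\text{ monic}.
\]
The branches of $h_1\bmod u$ lie on $C_I$, and those of $h_2\bmod u$ lie on $C_{I^c}$.

Since $f$ is reduced, these two reductions are coprime in $k((x))[y]$. For $R'=V/u^n$ we therefore have
\[
R'((x))[y]/(h)=R'((x))[y]/(h_1)\times R'((x))[y]/(h_2).
\]
By uniqueness of lifts, the idempotent of the first factor is $\sum e_\gamma$, summed over the branches of $C_I$ at $P$. The trace of $y$ on this factor lies in $R'[[x]]$, because $h_1$ is monic with coefficients in $R'[[x]]$. Its residue is zero. Summing over $P$ gives $\alpha(\lambda_I)\equiv0\pmod{u^n}$ for all $n$.
\end{proof}

The functions $r_\gamma$ depend on the presentation of the deformation, but their differentials at the origin do not. Write $k[\eps]$ for the dual numbers.

\begin{lem}[First variation]\label{lem:variation}
For a monic lift $h=f+\eps g\in k[\eps][[x]][y]$, we have
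\[
r_\gamma(h)=-\eps\Res_\gamma\frac{g\,dx}{f_y}.
\]
This depends only on the isomorphism class of $k[\eps][[x]][y]/(h)$ as a deformation of $A$.
\end{lem}

\begin{proof}
The substitution $y\mapsto y-\eps g/f_y$ defines an isomorphism of $k[\eps]((x))$-algebras
\begin{equation}\label{eq:trivialization}
k[\eps]((x))[y]/(h)\xrightarrow{\simeq}K[\eps].
\end{equation}
The formula follows from $r_\gamma(f)=0$ and the compatibility of residues with the trace of the separable extension $K_\gamma/k((x))$ \cite[Chapter~II]{Ser88}.

If $f+\eps g$ and $f+\eps g'$ define isomorphic deformations, then $g-g'$ lies in the ideal $(f,f_x,f_y)$. On each branch $f_x\,dx=-f_y\,dy$. Hence $(g-g')\,dx/f_y$ lies in $A\,dx+A\,dy$, and it has no pole on the normalization.
\end{proof}

\begin{lem}[Deforming the curve with the sheaf]\label{lem:matrix}
Let $F$ be a torsion-free sheaf of rank one on $C$. Let $P$ be a singular point, let $M=\widehat F_P$, and let $\psi\in\End_{k[[x]]}(M)$. There is a tangent vector $v\in T_0S$ such that $F$ extends to a $k[\eps]$-flat coherent sheaf on $\cC_v$ and
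\[
dr_\gamma(v)=
\begin{cases}
\Res_{x=0}\Tr\bigl(e_\gamma\psi\mid M[1/x]\bigr)\,dx&\text{if $\gamma$ is a branch at $P$},\\
0&\text{otherwise}.
\end{cases}
\]
\end{lem}

\begin{proof}
\emph{The local deformation.}
The $K$-module $M[1/x]$ is free of rank one. Thus $M$ is free of rank $d$ over $k[[x]]$, and $y$ acts on it by an endomorphism $\varphi$ with characteristic polynomial $f$. Put
\[
h=\det(y-\varphi-\eps\psi),\qquad A_\eps=k[\eps][[x]][y]/(h).
\]
Let $M_\eps$ be $M[\eps]$, with $y$ acting as $\varphi+\eps\psi$. By the Cayley--Hamilton theorem it is an $A_\eps$-module. The module $M_\eps[1/x]$ is cyclic over $A_\eps[1/x]$ by Nakayama's lemma, and both are free of rank $d$ over $k[\eps]((x))$. Hence $M_\eps[1/x]$ is free of rank one over $A_\eps[1/x]$, and we may compute $r_\gamma(h)$ by taking traces on it.

The lifted idempotent of a branch $\gamma$ acts on $M_\eps[1/x]$ by a matrix $e+\eps e'$, where $e$ is the action of $e_\gamma$ on $M[1/x]$. Idempotence gives $ee'e=0$ and $(1-e)e'(1-e)=0$. Since $\varphi$ commutes with $e$, it follows that $\Tr(e'\varphi)=0$. Therefore
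\begin{equation}\label{eq:matrix}
r_\gamma(h)=\Res_{x=0}\Tr\bigl((e+\eps e')(\varphi+\eps\psi)\bigr)\,dx
=\eps\Res_{x=0}\Tr(e\psi)\,dx.
\end{equation}

\emph{Globalization.}
We glue this local deformation to the trivial one away from $P$; compare \cite[Section~A]{FGvS99}. Use \eqref{eq:trivialization} to regard $A_\eps$ as a subring of $K[\eps]$. Lifting a generator of $M[1/x]$ identifies $M_\eps[1/x]$ with the $K[\eps]$-module $M[1/x]\otimes_KK[\eps]$, by a map that is the identity modulo $\eps$.

Let $\cK$ be the sheaf of total rings of fractions of $C$. Define subsheaves
\[
\cO'\subset\cK[\eps],\qquad F'\subset(F\otimes\cK)[\eps]
\]
as follows. Away from $P$ they are $\cO_C[\eps]$ and $F[\eps]$. At $P$ their sections are required to map into $A_\eps$ and $M_\eps$, respectively. Completion induces isomorphisms
\[
\cK_P/\cO_{C,P}\simeq K/A,\qquad (F\otimes\cK)_P/F_P\simeq M[1/x]/M.
\]
Since $A_\eps$ and $M_\eps$ are flat over $k[\eps]$, these isomorphisms show that the sequences
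\[
0\to\cO_C\xrightarrow{\eps}\cO'\to\cO_C\to0,
\qquad
0\to F\xrightarrow{\eps}F'\to F\to0
\]
are exact. Thus $(C,\cO')$ is a first-order deformation of $C$, and $F'$ is a flat extension of $F$ to it.

The map $\widehat{\cO'_P}\to A_\eps$ is a map of flat deformations of $A$, so it is an isomorphism. At the other singular points the deformation is trivial. By versality, $(C,\cO')$ is isomorphic as a deformation to $\cC_v$ for some $v\in T_0S$. Lemma~\ref{lem:variation} and \eqref{eq:matrix} give the stated values of $dr_\gamma(v)$.
\end{proof}

Let $H\subset\A^r$ be the hyperplane $a_1+\dots+a_r=0$.

\begin{prop}[Submersivity at simple sheaves]\label{prop:submersion}
Let $F$ be a $k$-point of $\Simp^\chi(\cC/S)$ over $0$. The composite
\[
T_F\Simp^\chi(\cC/S)\longrightarrow T_0S\xrightarrow{d\lambda}H(k)
\]
is surjective.
\end{prop}

\begin{proof}
Suppose that $\sum_ic_i\,d\lambda_i$ vanishes on the image of the first map, where $c_i\in k$. It suffices to prove that all the $c_i$ are equal. Let $c$ be the rational function on $C$ with constant value $c_i$ on $C_i$.

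Fix a singular point $P$, and put $M=\widehat F_P$. Each vector $v$ supplied by Lemma~\ref{lem:matrix} lies in the image of the first map, because $F$ extends over $\cC_v$. Hence
\[
\Res_{x=0}\Tr\bigl(c\,\psi\mid M[1/x]\bigr)\,dx=0
\qquad\text{for all }\psi\in\End_{k[[x]]}(M).
\]
Choose a basis of $M$, and let $\psi$ run through the matrix units multiplied by $x^m$ for $m\geq0$. We find that no entry of the matrix of $c$ has a pole. Thus $cM\subset M$, and so $cF_P\subset F_P$.

This holds at every singular point, so multiplication by $c$ is an endomorphism of $F$. Since $F$ is simple and has support $C$, the function $c$ is constant.
\end{proof}

\section{Fine compactified Jacobians}\label{sec:jacobians}

It remains to replace $\lambda$ by an algebraic map and to restrict to a line in $H$. Write $\pi\colon\cJ\to S$ and $\pi'\colon\cJ'\to S$ for the projections.

\begin{prop}\label{prop:algebraic}
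After replacing $S$ by an affine \'etale neighborhood of $0$, there is a morphism $\mu\colon S\to H$ with $\mu(0)=0$ and the following properties.
\begin{enumerate}
\item The morphisms $\mu\pi$ and $\mu\pi'$ are smooth.
\item If $s\in S$ satisfies $\mu_I(s)\neq0$ for all nonempty proper subsets $I$, then $\cC_s$ is geometrically integral.
\end{enumerate}
\end{prop}

\begin{proof}
The points of $S$ whose fiber is not geometrically integral form a closed set, cut out by functions $g_1,\dots,g_m$. Since all fibers are geometrically reduced, the fibers over this set are geometrically reducible. By Proposition~\ref{prop:reducible}, the product $\prod_I\lambda_I$ over all nonempty proper subsets is killed by every local $k$-algebra map
\[
R/(g_1,\dots,g_m)\longrightarrow k[[u]].
\]
This product is therefore nilpotent in the quotient. Indeed, in a noetherian local ring the primes of dimension at most one intersect in the nilradical, and a complete local domain over $k$ of dimension at most one with residue field $k$ embeds in $k[[u]]$. We obtain equations
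\[
\sum_i\lambda_i=0,\qquad\Bigl(\prod_I\lambda_I\Bigr)^N=\sum_lb_lg_l
\]
for some $N\geq1$ and $b_l\in R$.

View these as polynomial equations in the unknowns $\lambda_i$ and $b_l$. By Artin approximation \cite[Theorem~1.10]{Art69}, they have a solution on an \'etale neighborhood of $0$ that agrees with the given one modulo $\fm^2$. Let $\mu_i$ be the function that approximates $\lambda_i$. Then $\mu$ maps to $H$, vanishes at $0$, and satisfies (2).

The differentials of $\mu$ and $\lambda$ at $0$ agree. Since $\cJ$ and $\cJ'$ are smooth over $k$, Proposition~\ref{prop:submersion} shows that $\mu\pi$ and $\mu\pi'$ are smooth along the fibers over $0$. Their nonsmooth loci have closed images in $S$, by properness. Shrinking $S$ to avoid these images gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twin}]
For each nonempty proper subset $I$, the linear form $a\mapsto a_I$ is nonzero on $H$. Since $k$ is infinite, there is a vector $a\in H(k)$ on which none of these forms vanishes. Map $\A^1$ to $H$ by $t\mapsto ta$, and put
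\[
B=S\times_H\A^1,\qquad Z=\cJ\times_SB,\qquad Z'=\cJ'\times_SB.
\]
The schemes $Z$ and $Z'$ are proper over $B$, with fibers $J$ and $J'$ over $(0,0)$. They are smooth over $\A^1$ by Proposition~\ref{prop:algebraic}(1). On $B_\eta$ every function $\mu_I=ta_I$ is invertible, so all the curves over $B_\eta$ are geometrically integral by Proposition~\ref{prop:algebraic}(2). Lemma~\ref{lem:families}(2) now gives $Z_\eta=Z'_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:twin} and~\ref{thm:specialization} give the equivalence in $\CAlg(\SH(k))$ and part (2). The statement on \'etale cohomology follows by taking the stalk at $0$ of the \'etale version of \eqref{eq:relative}.

Since $p$ is proper, the projection formula gives an equivalence of commutative algebras
\[
p_*\one_J\otimes\KGL\simeq p_*p^*\KGL.
\]
The spectrum of global sections of the right side is the $E_\infty$-ring $\KH(J)$ \cite{Cis13,Hoy20}. The same holds for $J'$, so $\KH(J)\simeq\KH(J')$ as $E_\infty$-rings.
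\end{proof}

Over $\C$, the perverse truncations of $R\pi_*\Q$ induce the perverse filtration on its stalk $H^*(J,\Q)$ \cite{MSV21}. Our comparison respects this filtration, so it also refines \cite[Theorem~0.8(ii)]{BMSY25}.

\begin{cor}[The perverse filtration]\label{cor:perverse}
If $k=\C$, there is an isomorphism of graded rings $H^*(J,\Z)\simeq H^*(J',\Z)$ that identifies the perverse filtrations on rational cohomology.
\end{cor}

\begin{proof}
In the complex topology, \eqref{eq:relative} is an equivalence of algebras $R(q_0)_*\Z\simeq R(q'_0)_*\Z$ on $B_0=\mu^{-1}(0)$. Its stalk at $0$ is a ring isomorphism. It suffices to check that the perverse filtration can be computed on $B_0$.

Since $\mu\pi$ is smooth, $B_0$ is a smooth subvariety of $S$ of codimension $r-1$ near $0$, and $\pi$ is transverse to it. The inclusion $\iota\colon B_0\to S$ is therefore noncharacteristic for $R\pi_*\Q$ and for its perverse cohomology sheaves. On these sheaves $\iota^!\simeq\iota^*[2-2r]$ \cite[Section~5.4]{KS90}, so $\iota^*[1-r]$ takes them to perverse sheaves. Hence $\iota^*[1-r]$ commutes with the perverse truncations of $R\pi_*\Q$. The same applies to $\pi'$.
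\end{proof}

\begin{example}[A nonplanar singularity]\label{ex:nonplanar}
Let $C\subset\mathbb P^4_\C$ be the union of four lines through a point $P$ that span $\mathbb P^4$, and let $\nu$ be its normalization. The maximal ideal of $P$ is the conductor. A torsion-free sheaf $F$ of rank one is therefore the preimage in $\nu_*\bigoplus_i\cO(d_i)$ of a subspace $W\subset\C^4$ of the fiber at $P$, where $W$ projects onto each coordinate. If $W_I$ is the projection of $W$ to $\C^I$, then
\[
\chi(F_{C_I})=d_I+\dim W_I.
\]

For the polarization $(\frac14,\frac14,\frac14,\frac14)$, stability forces $d_i\geq0$ and $\sum_id_i+\dim W=1$. The only stable sheaf is $\cO_C$, so the fine compactified Jacobian has a single point. For the polarization $(\frac35,\frac35,\frac35,\frac15)$, every sheaf with all $d_i=0$ and $W$ a general plane is stable. Two such sheaves are isomorphic only if their planes lie in one orbit of the diagonal torus, and these orbits form a one-parameter family. The second fine compactified Jacobian is thus projective of positive dimension, and its second Betti number is nonzero. The planarity hypothesis in Theorem~\ref{thm:main} cannot be dropped.
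\end{example}

\end{document}
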